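\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\title{A short direct proof of the Mackey formula for Lusztig induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Mackey formula for Lusztig induction and restriction, for all finite reductive groups, directly from the definition. The proof uses only Lang's theorem, the basic structure of parabolic subgroups, and standard properties of Lefschetz numbers. It involves no case analysis and assumes no previously known case of the formula.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\overline{\mathbb F}_p$, and let $F$ be an endomorphism of $G$ some power of which is a Frobenius endomorphism. The main case is the Frobenius endomorphism of an $\mathbb F_q$-structure. When we write a parabolic subgroup as $P=LU$, we mean that $L$ is a Levi complement and $U$ is the unipotent radical. Put ${}^xM=xMx^{-1}$ and, for Levi subgroups $L$ and $M$,
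\[
\cS_G(L,M)=\{x\in G : L\cap{}^xM\text{ contains a maximal torus of }G\}.
\]

\begin{theorem}[Mackey formula]\label{main}
Let $P=LU$ and $Q=MV$ be parabolic subgroups of $G$ with $L$ and $M$ stable under $F$. Then
\[
{}^*R^G_{L\subset P}\circ R^G_{M\subset Q}
=\sum_{x\in L^F\backslash\cS_G(L,M)^F/M^F}
R^L_{L\cap{}^xM\subset L\cap{}^xQ}\circ
{}^*R^{{}^xM}_{L\cap{}^xM\subset P\cap{}^xM}\circ\operatorname{ad}x .
\]
\end{theorem}

\subsection*{Previous results}
The formula is due to Deligne when $P$ and $Q$ are $F$-stable \cite[2.5]{LS}, and to Deligne and Lusztig when $L$ or $M$ is a torus \cite{DL76,DL83}. Bonnaf\'e proved it for large $q$ \cite{Bo98} and in type $\mathrm A$ \cite{Bo00}. Bonnaf\'e and Michel \cite{BM} proved it when $q>2$, and when $G$ has no $F$-stable component of type ${}^2\mathrm E_6$, $\mathrm E_7$ or $\mathrm E_8$. Their proof uses the classifications of cuspidal local systems and of quasi-isolated elements, together with computer calculations. Taylor \cite{Ta} added further cases with $q=2$ and connected centre.

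In September 2026, Cotner \cite{Co} proved the formula for all connected reductive groups over finite fields. His proof is the simplest general one known to us. It reduces the formula to Bonnaf\'e's theorem for large $q$. The reduction uses the Glauberman correspondence, Deligne--Lusztig theory for disconnected groups, and bounds on Lusztig series. It also uses the theorem of Gaitsgory, Rozenblyum and Varshavsky \cite[Theorem 8.7.2]{GRV}, proved with higher categorical traces, that $R^G_{L\subset P}$ does not depend on $P$.

\subsection*{What is new}
Our contribution is the proof. It gives Theorem~\ref{main} with no restriction on $q$ or on the type, Suzuki and Ree groups included, and so covers all four cases of the main theorem of \cite{BM}. It uses none of the results just listed. Nor does it use the character formula, Green functions, the dual group or character sheaves. Everything that we assume is stated in Section~\ref{facts}. The independence of $P$ comes out as a corollary.

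The scalar product of two induced functions is computed by a variety $\Sigma$, which has one piece $\Sigma_w$ for each double coset $PwQ$. When $L={}^wM$, a torus action computes the contribution of $\Sigma_w$. The other pieces are the obstacle to a direct proof. Our observation is that they need not be computed: the Lefschetz character of each is a combination of functions induced from proper Levi subgroups of $L$, or of $M$ (Proposition~\ref{vanish}). They therefore contribute nothing for absolutely cuspidal functions, and a formal induction reduces the theorem to such functions.

The variety $\Sigma$ and the torus action come from Deligne and Lusztig \cite[\S6]{DL76}, \cite{DL83}. The reduction to absolutely cuspidal functions appears in \cite{Bo00,BM}; we reprove it in Section~\ref{end}. Lemma~\ref{key} adapts the method of Lusztig and B\'edard of repeatedly refining a parabolic subgroup by its Frobenius transform \cite{Be,Lu07}. See \cite[\S4]{Et} for a categorical account of the link between that method and Lusztig induction.

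\section{Standard facts}\label{facts}

Varieties are quasi-projective over $\overline{\mathbb F}_p$ and may be reducible. Fibres, preimages and intersections carry their reduced structure.

\subsection*{Groups}
Write $\cL(g)=g^{-1}F(g)$. By Lang's theorem, in Steinberg's form, $\cL$ maps every connected $F$-stable closed subgroup onto itself. The map $F$ is bijective, and both $F$ and $F^{-1}$ preserve the notions of maximal torus, parabolic subgroup and Levi decomposition. A connected unipotent group is isomorphic as a variety to an affine space.

The following hold for any parabolic subgroups $P=LU$ and $Q=MV$; see \cite[Chapters 1, 2 and 5]{DM}.
\begin{itemize}
\item[(G1)] The double cosets $PwQ$ are locally closed and finite in number. The natural map $L\backslash\cS_G(L,M)/M\to P\backslash G/Q$ is bijective.
\item[(G2)] Suppose that $L$ and $M$ share a maximal torus. Then $L\cap Q=(L\cap M)(L\cap V)$ is a parabolic subgroup of $L$. The group $P\cap Q$ is the semidirect product of $L\cap M$ with a connected unipotent normal subgroup $R_u(P\cap Q)$. Also $P\cap V=(L\cap V)(U\cap V)$, and $U\cap V$ is connected.
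\item[(G3)] If $J=KN$ is a parabolic subgroup of $L$, then $JU=K(NU)$ is a parabolic subgroup of $G$.
\item[(G4)] The centralizer of $Z(L)^\circ$ in $G$ is $L$.
\end{itemize}

If $H\subset G$ is a closed subgroup and $X$ is an affine $H$-variety, then $G\times^HX$ denotes the quotient of $G\times X$ by the action
\begin{equation}\label{action}
h\cdot(g,\xi)=(gh^{-1},h\xi).
\end{equation}
It is a variety: embedding $X$ in an $H$-module realizes it as a closed subvariety of a vector bundle over $G/H$. Our quotients by infinite groups are all locally closed subvarieties of such spaces.

\subsection*{Lefschetz numbers}
If a finite group $\Gamma$ acts on a variety $X$, put
\[
[X](\gamma)=\sum_i(-1)^i\operatorname{Tr}\bigl(\gamma,H^i_c(X,\overline{\mathbb Q}_\ell)\bigr)\qquad(\ell\ne p).
\]
This is an integer-valued class function on $\Gamma$ with the following properties \cite[Chapter 10]{DM}.
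\begin{itemize}
\item[(L1)] $[X]$ is additive over finite partitions into locally closed $\Gamma$-stable subsets.
\item[(L2)] If all fibres of an equivariant morphism $X\to X'$ are isomorphic to $\mathbb A^d$, then $[X]=[X']$. This includes bijective morphisms.
\item[(L3)] $[X\times X']=[X][X']$. If a finite group $\Gamma\times\Delta$ acts on $X$, then
$[X/\Delta](\gamma)=|\Delta|^{-1}\sum_{\delta\in\Delta}[X](\gamma,\delta)$.
\item[(L4)] If a torus $D$ acts on an affine variety $X$ and commutes with $\Gamma$, then $[X]=[X^D]$.
\end{itemize}
Property (L2) needs neither separability nor local triviality. Indeed, if $\Phi$ is the Frobenius map for a field $\mathbb F_r$ over which everything is defined, then $[X](\gamma)$ is the value at $t=\infty$ of the rational function $-\sum_{n\ge1}|X^{\gamma\Phi^n}|t^n$. Passing from $X'$ to $X$ replaces $t$ by $r^dt$.

\subsection*{Lusztig induction}
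We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$ and give class functions their usual Hermitian product. Let $P=LU$ with $F(L)=L$. The group $G^F\times L^F$ acts on
\[
Y_U=\{y\in G:\cL(y)\in U\}
\]
by $y\mapsto gyl^{-1}$. Lusztig induction \cite{Lu76} is given by
\begin{equation}\label{def}
(R^G_{L\subset P}\lambda)(g)=\frac1{|L^F|}\sum_{l\in L^F}[Y_U](g,l)\,\lambda(l),
\end{equation}
and ${}^*R^G_{L\subset P}$ is its adjoint. By (L2), using $Y_{F(U)}$ or its image in $G/U$ gives the same map.

Induction is transitive: if $J=KN$ is a parabolic subgroup of $L$ with $F(K)=K$, then
\begin{equation}\label{trans}
R^G_{L\subset P}\circ R^L_{K\subset J}=R^G_{K\subset JU}.
\end{equation}
This follows from (L2) and (L3), since by Lang's theorem multiplication induces a bijection $\bigl(Y_U\times(L\cap\cL^{-1}(N))\bigr)/L^F\to Y_{NU}$.

Let $I(G)$ be the sum of the images of all the maps $R^G_{L\subset P}$ with $L\ne G$. A class function on $G^F$ is \emph{absolutely cuspidal} if it is orthogonal to $I(G)$, that is, if all its proper Lusztig restrictions vanish. Every class function is the sum of an element of $I(G)$ and an absolutely cuspidal function.

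\section{Varieties with induced Lefschetz character}

\begin{lemma}\label{key}
Let $J=KN$ be a proper parabolic subgroup of $G$; neither $J$ nor $K$ need be $F$-stable. Let $\Gamma$ be a finite group, $X$ an affine $K\times\Gamma$-variety, and $f\colon X\to G$ a $\Gamma$-invariant morphism such that
\begin{equation}\label{equiv}
f(k\xi)=k\,f(\xi)\,F(k)^{-1}\qquad(k\in K,\ \xi\in X).
\end{equation}
Let $K$ act on $G\times X$ as in \eqref{action}, and put
\[
Z(N,K,f)=\{(g,\xi)\in G\times X:\cL(g)\in Nf(\xi)\}/K .
\]
Let $G^F$ act on this variety by left multiplication on $g$, and $\Gamma$ through $X$. Then for each $\gamma\in\Gamma$ the function $[Z(N,K,f)](\,\cdot\,,\gamma)$ lies in $I(G)$.
\end{lemma}

\begin{proof}
The notation $Z(N,H,f)$ makes sense for any closed subgroup $H\subset J$ that acts on the source of $f$ and satisfies \eqref{equiv}. We argue by induction on $\dim K$.

\smallskip
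\emph{Step 1: we make $f$ take values in $K$.}
Let $X'=J\times^KX$, which is isomorphic to the affine variety $N\times X$. Define $f'\colon X'\to G$ by $f'(j,\xi)=jf(\xi)F(j)^{-1}$. Then $Z(N,K,f)=Z(N,J,f')$. Partition this variety according to the double coset $JwF(J)$ that contains the value of $f'$. By (L1) it suffices to treat one piece, say $Z'$.

Fix a maximal torus $T\subset K$. By (G1) and the conjugacy of maximal tori in $K$ and in $F(K)$, we may choose $w$ with ${}^wF(T)=T$. Write $w=e^{-1}F(e)$. Conjugate $J,K,N,T$ by $e$, letting ${}^ej$ act on $X'$ as $j$ did, and replace $f'$ by $ef'F(e)^{-1}$. The map $g\mapsto ge^{-1}$ identifies the old variety with the new one equivariantly. So we may assume that
\[
w=1\qquad\text{and}\qquad F(T)=T.
\]
Now $K$ and $F^{-1}(K)$ share the torus $T$, so (G2) applies to $J$ and $F^{-1}(J)$. Put
\[
H=J\cap F^{-1}(J),\qquad K_1=K\cap F^{-1}(K),\qquad X_1=f'^{-1}(J).
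\]
The variety $X_1$ is affine, and $H/K_1$ is an affine space.

Every $J$-orbit in $f'^{-1}(JF(J))$ meets $X_1$, because $f'(\xi)=jF(j')$ implies $f'(j'\xi)=j'j$. For $\xi\in X_1$ and $j\in J$, we have $j\xi\in X_1$ if and only if $j\in H$. Hence all fibres of the natural map $Z(N,K_1,f'|_{X_1})\to Z'$ are isomorphic to $H/K_1$.

Let $f_1\colon X_1\to K$ be $f'$ followed by the projection $J\to K$. Then $Nf_1(\xi)=Nf'(\xi)$. Moreover $f_1$ satisfies \eqref{equiv} for $k\in K_1$, since $k$ and $F(k)$ both lie in $K$. By (L2),
\[
[Z']=[Z(N,K_1,f_1)].
\]

\smallskip
\emph{Step 2: the case $F(K)=K$.}
Here $K_1=K$. By Lang's theorem in $K$, each $K$-orbit in $X_1$ meets $X_0=f_1^{-1}(1)$ in exactly one $K^F$-orbit. So the map $(Y_N\times X_0)/K^F\to Z(N,K,f_1)$ is bijective. By (L2), (L3) and \eqref{def},
\[
[Z'](\,\cdot\,,\gamma)=R^G_{K\subset J}\bigl([X_0](\,\cdot\,,\gamma)\bigr)\in I(G).
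\]

\smallskip
\emph{Step 3: the case $F(K)\ne K$.}
Here $\dim K_1<\dim K$. Put $C=K\cap F^{-1}(N)$ and $N_1=CN$. By (G2) and (G3), $K_1N_1$ is a proper parabolic subgroup of $G$.

For $c\in C$ we have $\cL(gc)=c^{-1}\cL(g)F(c)$ and $F(c)\in N$. Since $f_1(\xi)$ normalizes $N$,
\[
\cL(g)\in Nf_1(\xi)\iff\cL(gc)\in c^{-1}Nf_1(\xi).
\]
As $N_1=C\ltimes N$, the map $(g,\xi,c)\mapsto(gc,\xi)$ is therefore an isomorphism
\[
\{(g,\xi):\cL(g)\in Nf_1(\xi)\}\times C\longrightarrow\{(g,\xi):\cL(g)\in N_1f_1(\xi)\}.
\]
It commutes with $G^F\times\Gamma$, and with $K_1$ if $K_1$ acts on $C$ by conjugation. Inverting it and forgetting $c$ gives a morphism $Z(N_1,K_1,f_1)\to Z(N,K_1,f_1)$ whose fibres are isomorphic to the affine space $C$. Thus $[Z']=[Z(N_1,K_1,f_1)]$, and the induction hypothesis applies.
\end{proof}

\section{Absolutely cuspidal functions}

Let $P=LU$ and $Q=MV$ be as in Theorem~\ref{main}. The group $L^F\times M^F$ acts on
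\[
\Sigma=\{(x,u,v)\in G\times U\times V:F(x)=uxv\}
\]
by $(x,u,v)\mapsto(lxm^{-1},{}^lu,{}^mv)$. By Lang's theorem, the map $(g,h)\mapsto(g^{-1}h,\cL(g)^{-1},\cL(h))$ induces an equivariant bijective morphism $(Y_U\times Y_V)/G^F\to\Sigma$. So, for class functions $\lambda$ on $L^F$ and $\mu$ on $M^F$, properties (L2) and (L3) give
\begin{equation}\label{scalar}
\langle R^G_{L\subset P}\lambda,R^G_{M\subset Q}\mu\rangle
=\frac1{|L^F||M^F|}\sum_{l\in L^F,\ m\in M^F}[\Sigma](l,m)\,\lambda(l)\overline{\mu(m)}.
\end{equation}
For $w\in\cS_G(L,M)$, let $\Sigma_w$ be the part of $\Sigma$ where $x\in PwQ$. By (G1) and (L1), we have $[\Sigma]=\sum_w[\Sigma_w]$, where $w$ runs over $L\backslash\cS_G(L,M)/M$.

\begin{proposition}\label{vanish}
If $L\not\subset{}^wM$, then $[\Sigma_w](\,\cdot\,,m)\in I(L)$ for all $m\in M^F$. If ${}^wM\not\subset L$, then $[\Sigma_w](l,\,\cdot\,)\in I(M)$ for all $l\in L^F$.
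\end{proposition}

\begin{proof}
The map $(x,u,v)\mapsto(x^{-1},v^{-1},u^{-1})$ exchanges the roles of $P$ and $Q$, so it suffices to prove the first statement. Put $K=L\cap{}^wM$ and $N=L\cap{}^wV$. By (G2), $KN$ is a proper parabolic subgroup of $L$. We apply Lemma~\ref{key} in the group $L$, with $\Gamma=M^F$ and
\begin{gather*}
X=\{(a,y,u,v)\in U\times wQ\times U\times V:uyvF(ay)^{-1}\in L\},\\
f(a,y,u,v)=uyvF(ay)^{-1}.
\end{gather*}
The commuting actions of $k\in K$ and $m\in M^F$ are
\[
k\cdot(a,y,u,v)=({}^ka,\,ky,\,{}^ku,\,v),\qquad
m\cdot(a,y,u,v)=(a,\,ym^{-1},\,u,\,{}^mv).
\]
The variety $X$ is affine, and $f$ is $M^F$-invariant and satisfies \eqref{equiv}. It remains to show that $[Z(N,K,f)]=[\Sigma_w]$.

A point of $Z(N,K,f)$ is a $K$-orbit of tuples $(l,n,a,y,u,v)$ in $L\times N\times U\times wQ\times U\times V$ satisfying
\begin{equation}\label{tuple}
\cL(l)=n\,uyv\,F(ay)^{-1}.
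\end{equation}
Here $k\in K$ sends $(l,n)$ to $(lk^{-1},{}^kn)$, and the condition defining $X$ follows from \eqref{tuple}. For any tuple, put
\[
x=lay\in PwQ,\qquad u'={}^l(nun^{-1}a^{-1})\in U,\qquad v'=(y^{-1}ny)\,v\in V.
\]
These three elements are unchanged by $K$. We have $u'xv'=lnuyv$, so \eqref{tuple} is equivalent to $F(x)=u'xv'$. Thus $(x,u',v')$ defines a morphism $Z(N,K,f)\to\Sigma_w$, which is $L^F\times M^F$-equivariant.

To give a tuple over a point $(x,u',v')\in\Sigma_w$ is to give an arbitrary $n\in N$ and an arbitrary factorization $x=(la)y$ with $la\in P$ and $y\in wQ$. The elements $u$ and $v$ are then determined. The group $P\cap{}^wQ$ acts simply transitively on these factorizations by $(la,y)\mapsto(lah^{-1},hy)$, extending the action of $K$. So, by (G2), each fibre is isomorphic to
\[
\bigl((P\cap{}^wQ)\times N\bigr)/K\cong R_u(P\cap{}^wQ)\times N.
\]
This is an affine space, and (L2) completes the proof.
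\end{proof}

\begin{proposition}\label{torus}
If $L={}^wM$, then $[\Sigma_w]$ is the permutation character of $L^F\times M^F$ on the finite set $wM\cap G^F$.
\end{proposition}

\begin{proof}
Here $PwQ=U(wM)V$. Consider the affine variety
\[
\Sigma'=\{(y,a,u,b,v)\in wM\times U\times U\times V\times V:F(ayb)=uyv\},
\]
on which $(l,m)$ acts by $(y,a,u,b,v)\mapsto(lym^{-1},{}^la,{}^lu,{}^mb,{}^mv)$. It maps equivariantly to $\Sigma_w$ by
\[
(y,a,u,b,v)\longmapsto(ayb,\ ua^{-1},\ b^{-1}v).
\]
A fibre is the set of factorizations $x=ayb$ of a given $x\in PwQ$. Since $P\cap{}^wV=U\cap{}^wV$ by (G2), the factor $y$ is determined by $x$, and the fibre is isomorphic to $U\cap{}^wV$. Hence $[\Sigma_w]=[\Sigma']$.

Let $D$ be the identity component of the group
\[
\{(s,t)\in Z(L)^\circ\times Z(M)^\circ:\cL(s)={}^w\cL(t)\}.
\]
By Lang's theorem this group maps onto both factors, and so does the torus $D$. For $(s,t)\in D$ and $y\in wM$ we have $syt^{-1}=F(s)yF(t)^{-1}$. Therefore $D$ acts on $\Sigma'$ by
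\[
(y,a,u,b,v)\longmapsto(syt^{-1},\ {}^sa,\ {}^{F(s)}u,\ {}^tb,\ {}^{F(t)}v),
\]
and this action commutes with $L^F\times M^F$.

By (G4), a fixed point of $D$ has $a=u=b=v=1$. The points of $\Sigma'$ with this property form the finite set $wM\cap G^F$. This set is $D$-stable, hence fixed pointwise because $D$ is connected. Now apply (L4).
\end{proof}

Suppose that $\lambda$ and $\mu$ are absolutely cuspidal. By Proposition~\ref{vanish}, the pieces $\Sigma_w$ with $L\ne{}^wM$ contribute nothing to \eqref{scalar}. By Proposition~\ref{torus}, the other pieces add up to the permutation character of $\{x\in G^F:{}^xM=L\}$. The pair $(l,m)$ fixes $x$ exactly when $m=x^{-1}lx$. So
\begin{equation}\label{cusp}
\langle R^G_{L\subset P}\lambda,R^G_{M\subset Q}\mu\rangle
=\frac1{|M^F|}\sum_{x\in G^F,\ {}^xM=L}\langle\lambda,{}^x\mu\rangle .
\end{equation}

\section{Proof of Theorem~\ref{main}}\label{end}

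Let $\lambda$ and $\mu$ be arbitrary class functions on $L^F$ and $M^F$. For $x\in\cS_G(L,M)^F$, put
\[
\lambda_x={}^*R^L_{L\cap{}^xM\subset L\cap{}^xQ}(\lambda),\qquad
\mu_x={}^*R^{{}^xM}_{L\cap{}^xM\subset P\cap{}^xM}({}^x\mu).
\]
The product $\langle\lambda_x,\mu_x\rangle$ depends only on $L^FxM^F$, which has $|L^F||M^F|/|(L\cap{}^xM)^F|$ elements. By adjunction, the theorem is thus equivalent to the identity
\begin{equation}\label{M}
\langle R^G_{L\subset P}\lambda,R^G_{M\subset Q}\mu\rangle
=\sum_{x\in\cS_G(L,M)^F}\frac{|(L\cap{}^xM)^F|}{|L^F||M^F|}\,\langle\lambda_x,\mu_x\rangle .
\end{equation}
We prove it for all $G$ at once, by induction on $\dim L+\dim M$.

If $\lambda$ and $\mu$ are absolutely cuspidal, the terms with ${}^xM\ne L$ vanish, and \eqref{M} is \eqref{cusp}. Both sides of \eqref{M} are sesquilinear. Exchanging $(L,P,\lambda)$ with $(M,Q,\mu)$ replaces each side by its complex conjugate. It therefore remains to treat
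\[
\lambda=R^L_{K\subset J}\kappa,
\]
where $J=KN$ is a proper parabolic subgroup of $L$ with $F(K)=K$.

For $z\in\cS_G(K,M)^F$, put
\[
\tau(z)=|(K\cap{}^zM)^F|\,
\bigl\langle{}^*R^K_{K\cap{}^zM\subset K\cap{}^zQ}(\kappa),\
{}^*R^{{}^zM}_{K\cap{}^zM\subset JU\cap{}^zM}({}^z\mu)\bigr\rangle .
\]
By \eqref{trans} and the induction hypothesis for $K$ and $M$ in $G$, the left side of \eqref{M} is
\begin{equation}\label{left}
\frac1{|K^F||M^F|}\sum_{z\in\cS_G(K,M)^F}\tau(z).
\end{equation}
On the right side, adjunction and the induction hypothesis for $K$ and $L\cap{}^xM$ in $L$ give
\begin{align*}
\langle\lambda_x,\mu_x\rangle
&=\bigl\langle R^L_{K\subset J}\kappa,\ R^L_{L\cap{}^xM\subset L\cap{}^xQ}\,\mu_x\bigr\rangle\\
&=\frac1{|K^F||(L\cap{}^xM)^F|}\sum_{y\in L^F,\ yx\in\cS_G(K,M)}\tau(yx).
\end{align*}
To check the last line, put $z=yx$. Then $y\in\cS_L(K,L\cap{}^xM)$ if and only if $z\in\cS_G(K,M)$, and ${}^y\mu_x=\mu_z$. Also $(J\cap{}^zM)(U\cap{}^zM)=JU\cap{}^zM$ by (G2), so the adjoint of \eqref{trans} gives
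\[
{}^*R^{L\cap{}^zM}_{K\cap{}^zM\subset J\cap{}^zM}(\mu_z)
={}^*R^{{}^zM}_{K\cap{}^zM\subset JU\cap{}^zM}({}^z\mu).
\]

Each $z\in\cS_G(K,M)^F$ equals $yx$ for exactly $|L^F|$ pairs $(y,x)\in L^F\times\cS_G(L,M)^F$. Hence the right side of \eqref{M} also equals \eqref{left}. This proves Theorem~\ref{main}.\qed

\medskip
The usual argument now recovers \cite[Theorem 8.7.2]{GRV}.

\begin{corollary}
The map $R^G_{L\subset P}$ does not depend on $P$.
\end{corollary}

\begin{proof}
Use induction on $\dim G$, and assume $L\ne G$. Take $M=L$ and $\mu=\lambda$ in \eqref{M}. By induction the right side depends on neither $P$ nor $Q$. So $R^G_{L\subset P}\lambda-R^G_{L\subset Q}\lambda$ has norm zero.
\end{proof}

\end{document}
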